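\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\X}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\title[Shortest Paths in CAT(0) Complexes]{An Intrinsic Forward-Backward Method for Shortest Paths in CAT(0) Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study shortest paths in finite CAT(0) simplicial complexes whose Euclidean simplices have arbitrary shapes.
We give a deterministic forward-backward method that refines convex upper models of the distances to the two endpoints, and whose linear rate does not depend on these shapes.
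In dimension at most three, it yields a path within $\eps$ of the shortest in time polynomial in the input size and $\log(1/\eps)$.
This answers a question of Lubiw, Maftuleac, and Owen about two-dimensional complexes.
Without the curvature condition, the three-dimensional problem is NP-hard.
In arbitrary dimension we obtain a quasi-polynomial algorithm.
The same bounds hold for means, medians, and circumcenters.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic task of computational geometry is to join two points $s,t$ of a polyhedral space $\X$ by a path $c$ such that
\begin{equation}\label{eq:problem}
  \operatorname{length}(c)\le d(s,t)+\eps ,
\end{equation}
where $d$ is the intrinsic distance and $\eps>0$.
We count an algorithm as \emph{polynomial} if its running time on a Turing machine is polynomial in the input size and in $\log(1/\eps)$.

For polyhedral domains in $\R^3$ the problem is NP-hard~\cite{CR}, even when the obstacles are axis-aligned boxes~\cite{MS}.
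Discretization gives approximation schemes whose cost is polynomial in $1/\eps$~\cite{Pap,AMS}.
It was observed in~\cite{GL} that the hard instances of~\cite{MS} are not CAT(0).
This suggests that global nonpositive curvature may make the problem tractable.

Several special classes support this view.
Owen and Provan~\cite{OP} gave a polynomial algorithm for the space of phylogenetic trees, and it was extended to CAT(0) orthant spaces in~\cite{MOP}.
Two-dimensional rectangular complexes and planar complexes were treated in~\cite{CM} and~\cite{Maf}.
For CAT(0) cube complexes, the first algorithm is due to Ardila, Owen, and Sullivant~\cite{AOS}, and the first polynomial one to Hayashi~\cite{Hay}.
Hayashi's method applies to any CAT(0) space in which geodesics of length at most some $D$ can be computed.
Its cost grows polynomially with $d(s,t)/D$.
When cells may be thin or tiny, the evident choices of $D$ are exponentially small in the input size.

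General two-dimensional CAT(0) complexes were studied by Lubiw, Maftuleac, and Owen~\cite{LMO}.
They showed that the shortest path map of a single source can have exponential size, and they asked whether the shortest path problem is polynomial or NP-hard on these complexes.
We are not aware of an answer.
The question also matters for optimization, since the algorithms of~\cite{Bac,GLLN} for means and medians call a geodesic oracle.

One step of our proof resembles the analysis of the intrinsic Riemannian proximal gradient method by Bergmann, Jasa, John, and Pfeffer~\cite{BJJP}.
They bound the outcome of a forward and a backward step by the minimum of an upper model.
They then restrict this minimum to a geodesic segment, a device they attribute to Mart\'inez-Rubio, Pokutta, and Roux.
Convexity leaves a combination of two values with weights $1-\theta$ and $\theta$, and rates follow without any Fej\'er monotonicity.
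We use a similar restriction for the value functions of a dynamic program.
In our setting the weight $1-\theta$ goes to an unknown optimal crossing point and the weight $\theta$ to a point with a known value.
The loss per step is then a small multiple of the \emph{current} error.

Other ingredients have precedents as well.
Geometric grids for shortest paths appear in~\cite{Pap,AMS}, and compression of convex value functions in~\cite{HKLOS}.
Both give a cost polynomial in $1/\eps$.
Our algorithm for arbitrary dimension combines Savitch's recursion~\cite{Sav} with the convex hull formulation of Balas~\cite{Bal}.
The latter underlies the shortest path relaxation in~\cite{MUPT}, which is not exact in general.

\subsection{Contributions}
We treat finite CAT(0) simplicial complexes with $m$ maximal simplices and rational squared edge lengths.
We assume nothing about angles or aspect ratios, and the complex need not be pure or a manifold.
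The main results are these.
\begin{itemize}
  \item Theorem~\ref{thm:rate} shows that each phase of our method divides the error by $100$.
  \item Theorem~\ref{thm:sandwich} shows that, in dimension three, the points of a triangle that lie on almost shortest paths can be enclosed in a polygon with few vertices, at the price of a constant factor in the excess length.
  \item Theorems~\ref{thm:time} and~\ref{thm:path} solve~\eqref{eq:problem} in polynomial time in dimension at most three. The case of dimension two answers the question in~\cite{LMO}.
  \item Theorems~\ref{thm:qp} and~\ref{thm:path} solve~\eqref{eq:problem} in every dimension in time $m^{O(\log m)}$ times a polynomial. The problem is therefore not NP-hard unless all of NP has quasi-polynomial algorithms.
\end{itemize}
We do not obtain polynomial time in dimension four or higher.

\subsection{Organization}
Section~\ref{sec:prelim} fixes the input model and collects the tools we need.
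Section~\ref{sec:method} describes the method, and Section~\ref{sec:conv} proves its rate and running time.
Section~\ref{sec:high} deals with arbitrary dimension.
Section~\ref{sec:paths} passes from distances to paths, means, and medians, and Section~\ref{sec:concl} lists what remains open.
Theorem~\ref{thm:sandwich} is proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

The input is a simplicial complex on a finite vertex set $V$, given by its $m$ maximal simplices and by rational squared edge lengths $l_{ij}^2$.
These lengths must make every simplex a nondegenerate Euclidean simplex.
We use barycentric coordinates, so $\X\subset\R^V$ consists of the probability vectors whose support is a simplex.
A simplex is identified with its vertex set and with its closed realization.
If $\xi\in\R^V$ is supported on a simplex and has coordinate sum zero, its Euclidean length is given by
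$|\xi|^2=-\frac12\sum_{i,j}l_{ij}^2\xi_i\xi_j$.

A \emph{string} is a sequence $x_0,\dots,x_k$ in which consecutive points share a simplex.
Its length is $\sum_i|x_i-x_{i-1}|$, and $d(x,y)$ is the infimum of the lengths of strings from $x$ to $y$.
Let $\Lambda\ge1$ be an integer bound on the edge lengths, and let $H$ be an integer such that
\begin{equation}\label{eq:norms}
  |\xi|\le\Lambda\|\xi\|_1
  \quad\text{and}\quad
  \|\xi\|_1\le H|\xi|
\end{equation}
on every simplex.
The Gram matrices of the simplices are rational and positive definite, so we can compute such $\Lambda$ and $H$ with polynomially many bits.
Summing along strings gives $\|x-y\|_1\le H\,d(x,y)$ for all $x,y\in\X$.

Throughout, $(\X,d)$ is promised to be CAT(0).
This means that any two points are joined by a geodesic $\gamma\colon[0,1]\to\X$, and that for all $z\in\X$ and $\lambda\in[0,1]$
\begin{equation}\label{eq:cat0}
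  d^2(z,\gamma(\lambda))\le(1-\lambda)d^2(z,\gamma(0))+\lambda d^2(z,\gamma(1))-\lambda(1-\lambda)d^2(\gamma(0),\gamma(1)).
\end{equation}
In a CAT(0) space, the geodesic $[x,y]$ is unique and depends continuously on $x$ and $y$, and every local geodesic is a geodesic~\cite[Proposition~II.1.4]{BH}.
Moreover, $\lambda\mapsto d(\gamma(\lambda),\gamma'(\lambda))$ is convex for any two geodesics $\gamma,\gamma'$~\cite[Proposition~II.2.2]{BH}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
  \item[(i)] Straight segments in a simplex are geodesics.
  \item[(ii)] For any simplices $\sigma,\tau$, the distance $d$ is jointly convex on $\sigma\times\tau$.
  \item[(iii)] Every geodesic is a string of at most $m$ segments, which lie in distinct maximal simplices. In particular, $\X$ has diameter at most $m\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be an inner point of a straight segment, and let $\sigma=\supp z$.
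The segment lies in $\sigma$, and all points near $z$ have supports containing $\sigma$.
In the simplices containing $\sigma$, the orthogonal projections onto the affine hull of $\sigma$ agree on overlaps and do not lengthen strings.
The segment is therefore a local geodesic, which proves~(i).
Part~(ii) follows from~(i) and the convexity of the metric.
By~(i), the times that a geodesic spends in a maximal simplex form a closed interval.
A minimal subcover of $[0,1]$ by these intervals gives~(iii).
\end{proof}

We use the ellipsoid method in the following form~\cite[Section~4.3]{GLS}.
It is weak optimization over a truncated epigraph, carried out in the affine hull of the feasible set.

\begin{lemma}\label{lem:gls}
Let $P$ be a nonempty rational polytope given by inequalities.
Let $f\colon P\to\R$ be convex with known Lipschitz constant $M$, and suppose that $f$ can be evaluated at rational points to any additive precision.
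Given $\eta>0$, one can find a rational $z\in P$ with $f(z)\le\min_Pf+\eta$ in oracle time polynomial in the encoding lengths of $P$, $M$, and $\eta$.
\end{lemma}

Finally, for given $s,t\in\X$ we write
\[
  u=d(s,\cdot),\qquad w=d(t,\cdot),\qquad L=d(s,t),\qquad E=u+w-L\ge0 .
\]
We call $E$ the \emph{excess}.
For a simplex $e$, the set $K_e(r)=\{x\in e: E(x)\le r\}$ is compact and convex.
By the triangle inequality,
\begin{equation}\label{eq:excess}
  E(y)\le E(x)\qquad\text{for all } y\in[s,x]\cup[x,t].
\end{equation}

\section{The Intrinsic Forward-Backward Method}\label{sec:method}

In this section $\X$ has dimension at most three, and $s\ne t$ are vertices.
A \emph{port} is a simplex that is not maximal, so it is a vertex, an edge, or a triangle.
We write $e'\sim e$ if the ports $e,e'$ lie in a common simplex.

A \emph{model of $u$} is a family $U=(U_e)$ with one function per port.
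Each $U_e\colon e\to\R$ is convex, piecewise linear, and $\Lambda$-Lipschitz for $\|\cdot\|_1$, and satisfies $U_e\ge u$.
Models $W$ of $w$ are defined in the same way.
The method runs in phases.
A phase starts from models $\bar U,\bar W$ and an error bound $\Delta\le m\Lambda$.
It uses the parameters
\begin{equation}\label{eq:param}
  N=m+1,\qquad \theta=\frac1{20000N},\qquad
  h=\max\Bigl\{2^{-i}: i\in\mathbb N,\ 2^{-i}\le\frac{\Delta}{3600N\Lambda}\Bigr\}.
\end{equation}

\subsection*{Trust regions and grids}
Put $\hat L=\bar U_{\{t\}}(t)$ and
\[
  P_e=\{x\in e:\bar U_e(x)+\bar W_e(x)\le\hat L+3\Delta\},\quad
  P_e'=\{x\in e:\bar U_e(x)+\bar W_e(x)\le\hat L+86\Delta\}.
\]
A port is \emph{active} if $P_e\neq\emptyset$.
For an active port, start from the vertex set of $P_e'$ and delete vertices one at a time, as long as the convex hull of the remaining ones contains $P_e$.
When no further vertex can be deleted, call this hull the \emph{trust region} $Q_e$.
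Triangulate $Q_e$ without new vertices.

Let $\beta=1-\theta/2$, let $J$ be the least integer with $\beta^J\le h$, and let $\Gamma=\{0,1,\beta,\dots,\beta^J\}$.
For each simplex $S=\conv\{q_0,\dots,q_j\}$ of the triangulation, where $j\le2$, take the points
\[
  \frac{c_0q_0+\dots+c_jq_j}{c_0+\dots+c_j},\qquad c\in\Gamma^{j+1}\setminus\{0\}.
\]
Together they form the grid $G_e$.

\subsection*{One step}
Given a model $U$ of $u$, the \emph{forward step} carries it across one simplex:
\begin{equation}\label{eq:forward}
  F_e(x)=\min_{e'\sim e}\ \min_{y\in e'}\ \bigl\{U_{e'}(y)+|x-y|\bigr\},\qquad x\in e .
\end{equation}
The \emph{backward step} combines the result with the model from the start of the phase:
\begin{equation}\label{eq:backward}
  B_e(g)=\min\bigl\{(1-\theta)F_e(x)+\theta\,\bar U_e(q):\ x,q\in e,\ (1-\theta)x+\theta q=g\bigr\},\quad g\in G_e .
\end{equation}
For fixed $e'$, the two steps together form a convex program in at most four variables.
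The value $B_e(g)$ need not come from any path that the method has found.
It bounds $u(g)$ from above because $u$ is convex, and this is where the curvature condition enters.

For each $g\in G_e$ we store a \emph{label} $(\tilde g,a_g)$.
Here $\tilde g\in e$ has coordinates in $h\mathbb Z$, the value $a_g$ lies in $h\mathbb Z$, and
\begin{equation}\label{eq:label}
  \|\tilde g-g\|_1\le4h,\qquad B_e(g)+4\Lambda h\le a_g\le B_e(g)+6\Lambda h .
\end{equation}
Let $U_e^+$ be the largest convex function on $e$ that is $\Lambda$-Lipschitz for $\|\cdot\|_1$ and satisfies $U_e^+(\tilde g)\le a_g$ for all labels.
Over $e$, its epigraph is the convex hull of the labels plus the epigraph of $\Lambda\|\cdot\|_1$, so $U_e^+$ is piecewise linear.
On inactive ports put $U_e^+=U_e$.
We write $U^+=\mathcal T(U,\bar U)$.
Algorithm~\ref{alg} applies this map to both models.

\begin{algorithm}[ht]
\caption{Intrinsic Forward-Backward Method}\label{alg}
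\begin{algorithmic}[1]
\Require a CAT(0) complex of dimension at most three, vertices $s\ne t$, and $\eps\in(0,\frac12]$.
\Ensure a number in $[L,L+\eps]$.
\State Set $\Delta=m\Lambda$, and $U_e\equiv W_e\equiv m\Lambda$ for all ports $e$.
\While{$\Delta>\eps$}
  \State Set $\bar U=U$ and $\bar W=W$. Compute $h$, the trust regions, and the grids.
  \State Set $U_{\{s\}}=0$ and $W_{\{t\}}=0$.
  \For{$j=1,\dots,N$}
    \State Replace $U$ by $\mathcal T(U,\bar U)$ and $W$ by $\mathcal T(W,\bar W)$.
  \EndFor
  \State Replace $\Delta$ by $\Delta/100$.
\EndWhile
\State \Return $U_{\{t\}}(t)$.
\end{algorithmic}
\end{algorithm}

\section{Convergence}\label{sec:conv}

We first prove the linear rate.
We then bound the size of the trust regions and derive the running time.

\begin{assumption}[Standing assumptions]\label{ass}
The complex $\X$ is CAT(0) and has dimension at most three, and $s\ne t$ are vertices.
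\end{assumption}

Call a pair of models $(U,W)$ \emph{$\Delta$-accurate} if, for every port $e$,
\[
  U_e\le u+\Delta\quad\text{and}\quad W_e\le w+\Delta\qquad\text{on }K_e(100\Delta).
\]
The initial pair is $m\Lambda$-accurate by Lemma~\ref{lem:basic}(iii).
Suppose that $(\bar U,\bar W)$ is $\Delta$-accurate.
Since $E(t)=0$, we have $L\le\hat L\le L+\Delta$.
The definitions of $P_e$ and $P_e'$ then give
\begin{equation}\label{eq:nest}
  K_e(\Delta)\subset P_e\subset K_e(4\Delta),\qquad
  K_e(84\Delta)\subset P_e',\qquad
  \bar U_e+\bar W_e\le L+87\Delta\ \text{ on }P_e'.
\end{equation}

\subsection{Linear Rate}

The next lemma is our counterpart of the restriction argument in~\cite{BJJP}.

\begin{lemma}[Forward-backward inequality]\label{lem:fb}
Let Assumption~\ref{ass} hold, let $(\bar U,\bar W)$ be $\Delta$-accurate, and let $U$ be a model of $u$.
Then $U^+=\mathcal T(U,\bar U)$ is a model of $u$.
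For every active port $e$ and every $x\in Q_e$,
\begin{equation}\label{eq:fb}
  U_e^+(x)\le F_e(x)+\frac{\Delta}{100N}.
\end{equation}
\end{lemma}
\begin{proof}
The triangle inequality gives $F_e\ge u$, and the convexity of $u$ on $e$ gives $B_e(g)\ge u(g)$.
By~\eqref{eq:norms} and~\eqref{eq:label}, $a_g\ge u(\tilde g)$.
So $u$ is one of the functions competing in the definition of $U_e^+$, and $U^+$ is a model.
From~\eqref{eq:label} we also get
\begin{equation}\label{eq:atgrid}
  U_e^+(g)\le B_e(g)+10\Lambda h\qquad\text{for all }g\in G_e .
\end{equation}

Let $S=\conv\{q_0,\dots,q_j\}$ be a simplex of the triangulation of $Q_e$ that contains $x$.
Let $\alpha$ and $\alpha'$ be the affine functions that interpolate $\bar U_e$ and $\bar W_e$ at the vertices of $S$.
On $S$ we have $\bar U_e\le\alpha$ and $w\le\bar W_e\le\alpha'$ by convexity, and $\alpha+\alpha'\le L+87\Delta$ by~\eqref{eq:nest}.
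Hence
\begin{equation}\label{eq:chord}
  \alpha\le L+87\Delta-w\le u+87\Delta\le F_e+87\Delta\qquad\text{on }S .
\end{equation}

Write $x$ in the barycentric coordinates of $S$, and replace the coordinates smaller than $h$ by zero.
Call the resulting vector $b$, and put $x'=\sum_ib_iq_i/\sum_ib_i$.
At most two coordinates were changed, so $\|x-x'\|_1\le4h$.
Each nonzero $b_i$ lies between two consecutive powers of $\beta$ in $\Gamma$.
Thus $b$ is a convex combination of vectors $c\in\Gamma^{j+1}$ with $\beta b_i\le c_i\le b_i/\beta$ for all $i$.
After normalization, $x'=\sum_gp_g\,g$ is a convex combination of grid points.
The coordinates of each of these points in $S$ are at least $\beta^2\ge1-\theta$ times those of $x'$.
Each of them can therefore be written as
\[
  g=(1-\theta)x'+\theta q_g\qquad\text{with }q_g\in S,
\]
and averaging gives $\sum_gp_gq_g=x'$.

Now restrict the minimum in~\eqref{eq:backward} to the geodesic segment from $x'$ to $q_g$.
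This gives $B_e(g)\le(1-\theta)F_e(x')+\theta\alpha(q_g)$.
By the convexity of $U_e^+$, together with~\eqref{eq:atgrid} and~\eqref{eq:chord},
\[
  U_e^+(x')\le(1-\theta)F_e(x')+\theta\alpha(x')+10\Lambda h
  \le F_e(x')+87\theta\Delta+10\Lambda h .
\]
Both $U_e^+$ and $F_e$ are $\Lambda$-Lipschitz for $\|\cdot\|_1$, so passing from $x'$ to $x$ costs at most $8\Lambda h$.
By~\eqref{eq:param}, each of $87\theta\Delta$ and $18\Lambda h$ is at most $\Delta/(200N)$.
\end{proof}

\begin{theorem}\label{thm:rate}
Under Assumption~\ref{ass}, a phase of Algorithm~\ref{alg} turns a $\Delta$-accurate pair into a $(\Delta/100)$-accurate pair.
In particular, after $k$ phases,
\[
  L\le U_{\{t\}}(t)\le L+100^{-k}m\Lambda .
\]
\end{theorem}
\begin{proof}
Let $U^{(j)}$ be the model after $j$ steps of the phase, so that $U^{(0)}_{\{s\}}=0$.
Fix a port $e$ and a point $x\in K_e(\Delta)$.
By Lemma~\ref{lem:basic}(iii), $[s,x]$ is a string $s=x_0,\dots,x_n=x$ with $n\le m$.
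Each inner point of this string lies in two maximal simplices.
Hence all the supports $e_j=\supp x_j$ are ports, and $e_{j-1}\sim e_j$.
For $n<j\le N$ put $x_j=x$ and $e_j=e$.

By~\eqref{eq:excess} and~\eqref{eq:nest}, $x_j\in K_{e_j}(\Delta)\subset Q_{e_j}$ for all $j$.
Choose $e'=e_{j-1}$ and $y=x_{j-1}$ in~\eqref{eq:forward}.
Lemma~\ref{lem:fb} then gives
\[
  U^{(j)}_{e_j}(x_j)\le U^{(j-1)}_{e_{j-1}}(x_{j-1})+|x_j-x_{j-1}|+\frac{\Delta}{100N}.
\]
Summing over $j=1,\dots,N$ yields $U^{(N)}_e(x)\le u(x)+\Delta/100$.
The argument for $W$ is the same with $s$ and $t$ exchanged.
Since these bounds hold on $K_e(\Delta)$, the new pair is $(\Delta/100)$-accurate.
\end{proof}

\subsection{Size of the Trust Regions}

A trust region in an edge is an interval, so nothing more is needed in dimension two.
In a triangle, the number of vertices of $Q_e$ could conceivably multiply from one phase to the next.
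Convexity alone does not prevent this.
If a convex function vanishes on a disc and rises steeply outside it, every polygon between two of its sublevel sets has many vertices.
The next theorem shows that the excess cannot behave in this way.

\begin{theorem}\label{thm:sandwich}
Let Assumption~\ref{ass} hold, let $T$ be a triangle of $\X$, and let $r>0$.
Then $K_T(r)$ lies in the convex hull of $O\bigl(m\log^2(2+m\Lambda/r)\bigr)$ points of $K_T(21r)$.
The implied constant is absolute.
\end{theorem}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

The method does not need to know these points.
The greedy rule that defines $Q_e$ is within a constant factor of the best nested polygon; see~\cite{ABOSY} for the exact nested polygon problem.

\begin{corollary}\label{cor:size}
In every phase of Algorithm~\ref{alg}, each trust region has $O(m\nu^2)$ vertices, where $\nu=\log_2(m\Lambda/\eps)$.
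\end{corollary}
\begin{proof}
Let $e$ be an active triangle.
By~\eqref{eq:nest} and Theorem~\ref{thm:sandwich} with $r=4\Delta$, the set $P_e$ lies in the convex hull of $M=O(m\nu^2)$ points of $P_e'$.
By Carath\'eodory's theorem, $P_e\subset\conv Z_1$ for some set $Z_1$ of at most $3M$ vertices of $P_e'$.

Let $Z$ be the vertex set of $Q_e$, and assume $|Z|\ge4$.
Take $z\in Z$, with cyclic neighbors $z^-,z^+\in Z$.
Since $z$ cannot be deleted, $P_e$ has a point strictly on the same side of the line $z^-z^+$ as $z$.
So $Z_1$ has such a point too.
That point lies on the open arc of the boundary of $P_e'$ that runs from $z^-$ through $z$ to $z^+$.
No point lies on more than two of these $|Z|$ arcs.
Hence $|Z|\le2|Z_1|\le6M$.
\end{proof}

\subsection{Running Time}

\begin{theorem}\label{thm:time}
Let $\X$ be a CAT(0) complex of dimension at most three, and let $s,t\in\X$ be rational points.
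Then $d(s,t)$ can be computed to within $\eps$ in time polynomial in the input size and $\log(1/\eps)$.
\end{theorem}
\begin{proof}
We may assume $s\ne t$ and $\eps\le\frac12$.
Stellar subdivision at $s$ and $t$ makes both points vertices.
It preserves the metric and the rationality of squared lengths, and it leaves at most $16m$ maximal simplices.
So we may suppose that Assumption~\ref{ass} holds.

By Theorem~\ref{thm:rate}, Algorithm~\ref{alg} is correct and has $O(\nu)$ phases of $O(m)$ steps each.
There are $O(m)$ pairs $e'\sim e$.
We have $J=O(m\nu)$, so each grid has $O(m\nu^2\cdot J^3)=O(m^4\nu^5)$ points by Corollary~\ref{cor:size}.
Altogether the algorithm solves $O(m^6\nu^6)$ convex programs in at most four variables, each to accuracy $h/2$.

It remains to bound the bit sizes.
Taking $x=q=g$ in~\eqref{eq:backward} shows that a step raises the largest value of the models by at most $3\Lambda$.
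All labels lie in $h\mathbb Z$, so they have $O(\nu)$ bits throughout the run.
The affine pieces of the models are obtained from labels by convex hull computations in dimension at most three.
These pieces, the polygons $P_e$, $P_e'$, $Q_e$, and the grids can thus be computed in polynomial time, with bit sizes that do not accumulate over the phases.
Lemma~\ref{lem:gls} solves each convex program in polynomial time.
\end{proof}

In dimension two all ports are vertices or edges, and the count drops to $O(m^4\nu^3)$ programs.
Neither count depends on the angles of the complex or on its shortest edge.

\section{Complexes of Arbitrary Dimension}\label{sec:high}

We now drop the bound on the dimension.
Convex combinations of paths still certify upper bounds on the distance, and we can optimize over them with a single convex program.

\begin{theorem}\label{thm:qp}
Let $\X$ be a CAT(0) complex of any dimension, and let $s,t\in\X$ be rational points.
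Then $d(s,t)$ can be computed to within $\eps$ in time $m^{O(\log m)}$ times a polynomial in the input size and $\log(1/\eps)$.
\end{theorem}
\begin{proof}
For maximal simplices $\sigma,\tau$, let $C_{\sigma\tau}$ be the cone of pairs $(x,y)\in\R_+^\sigma\times\R_+^\tau$ with $\|x\|_1=\|y\|_1$.
Extend $d$ to a positively homogeneous function $\bar d$ on this cone.
By Lemma~\ref{lem:basic}(ii), $\bar d$ is subadditive on $C_{\sigma\tau}$.
Define functions on $C_{\sigma\tau}$, with values in $[0,\infty]$, by
\begin{align*}
  D_0^{\sigma\tau}(x,y)&=\inf\bigl\{|x-z|+|z-y|:\ z\in\R_+^{\sigma\cap\tau},\ \|z\|_1=\|x\|_1\bigr\},\\
  D_{j+1}^{\sigma\tau}(x,y)&=\inf\sum_\rho\bigl(D_j^{\sigma\rho}(x_\rho,z_\rho)+D_j^{\rho\tau}(z_\rho,y_\rho)\bigr).
\end{align*}
In the second line, $\rho$ runs over the maximal simplices.
The infimum is over all $(x_\rho,z_\rho)\in C_{\sigma\rho}$ and $(z_\rho,y_\rho)\in C_{\rho\tau}$ with $\sum_\rho x_\rho=x$ and $\sum_\rho y_\rho=y$.

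First, $D_j^{\sigma\tau}\ge\bar d$.
For $j=0$ this is the triangle inequality.
If it holds for $j$, then the summand with index $\rho$ is at least $\bar d(x_\rho,y_\rho)$, and subadditivity gives the claim for $j+1$.

Second, consider a string from $x$ to $y$ whose segments lie successively in maximal simplices $\sigma=\rho_0,\rho_1,\dots,\rho_{2^j}=\tau$.
Repeated simplices and segments of length zero are allowed.
Then $D_j^{\sigma\tau}(x,y)$ is at most the length of the string.
This is clear for $j=0$.
For the induction step, put all the mass on the middle simplex $\rho$, and let $z_\rho$ be any point of the segment in $\rho$.

Take any maximal simplices $\sigma\ni s$ and $\tau\ni t$, and let $j=\lceil\log_2(m+1)\rceil$.
By Lemma~\ref{lem:basic}(iii) and the two claims, $D_j^{\sigma\tau}(s,t)=d(s,t)$.
Unrolling the recursion expresses this number as the minimum of a sum of $2(2m)^j$ Euclidean norms.
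The feasible set is a rational polytope in $O(|V|(2m)^j)$ variables, all of which lie in $[0,1]$.
Lemma~\ref{lem:gls} completes the proof.
\end{proof}

\section{Geodesics, Means, and Medians}\label{sec:paths}

Both algorithms return a number, certified by convex combinations of paths.
We now recover an actual path.
Write $\mathsf T$ for the time bound of Theorem~\ref{thm:time} if $\dim\X\le3$, and for that of Theorem~\ref{thm:qp} otherwise, in each case up to a polynomial.

\begin{corollary}\label{cor:means}
Given rational points $y_1,\dots,y_n\in\X$ and rational weights $\omega_i\ge0$, each of the functions
\[
  \sum_i\omega_i\,d^2(\cdot,y_i),\qquad \sum_i\omega_i\,d(\cdot,y_i),\qquad \max_i d(\cdot,y_i)
\]
can be minimized over $\X$ to within $\eps$ in time $\mathsf T$.
\end{corollary}
\begin{proof}
As in~\cite{GLLN}, we treat the cells one at a time.
On each maximal simplex the function is convex and Lipschitz, and it can be evaluated by Theorem~\ref{thm:time} or~\ref{thm:qp}.
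Apply Lemma~\ref{lem:gls} to each maximal simplex and keep the best result.
\end{proof}

\begin{theorem}\label{thm:path}
Given rational points $s,t\in\X$, a string from $s$ to $t$ with rational points and length at most $d(s,t)+\eps$ can be computed in time $\mathsf T$.
\end{theorem}
\begin{proof}
Let $\gamma\colon[0,1]\to\X$ be the geodesic from $s$ to $t$.
We first show that, for rational $\lambda\in[0,1]$ and $\eta\in(0,1)$, we can compute $x_\lambda\in\X$ with
\begin{equation}\label{eq:point}
  \supp x_\lambda\subset\supp\gamma(\lambda),\qquad \|x_\lambda-\gamma(\lambda)\|_1\le\eta .
\end{equation}
By~\eqref{eq:cat0}, the function $\Psi=(1-\lambda)u^2+\lambda w^2$ satisfies
$\Psi(z)\ge\Psi(\gamma(\lambda))+d^2(z,\gamma(\lambda))$.
Put $\eta'=\eta/(2|V|+2)$.
Corollary~\ref{cor:means}, with accuracy $(\eta'/H)^2$, gives a point $z$ with $\|z-\gamma(\lambda)\|_1\le\eta'$.
The vector with coordinates $\max\{z_i-\eta',0\}$ is coordinatewise at most $\gamma(\lambda)$, and it is within $\eta/2$ of $\gamma(\lambda)$ in $\|\cdot\|_1$.
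Normalizing it gives~\eqref{eq:point}.
We take $x_0=s$ and $x_1=t$.

Now bisect $[0,1]$ recursively, to depth at most $b$.
An interval $[\lambda,\lambda']$ is split only if $x_\lambda$ and $x_{\lambda'}$ share no simplex.
By~\eqref{eq:point}, such an interval contains in its interior the time of a breakpoint of $\gamma$.
By Lemma~\ref{lem:basic}(iii), there are at most $m$ such intervals at each depth.
So the final partition has at most $mb+1$ intervals.

If $x_\lambda$ and $x_{\lambda'}$ share a simplex, join them by a segment.
Its length is at most $(\lambda'-\lambda)L+2\Lambda\eta$.
Each of the at most $m$ other intervals has length $2^{-b}$, so
\[
  \|x_\lambda-x_{\lambda'}\|_1\le\zeta:=2\eta+2^{-b}Hm\Lambda .
\]
Suppose $\zeta<1$, and normalize the coordinatewise minimum of $x_\lambda$ and $x_{\lambda'}$.
The resulting point shares a simplex with each of them and is within $\zeta$ of each in $\|\cdot\|_1$.
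Join $x_\lambda$ to $x_{\lambda'}$ through this point.
The whole string has length at most $L+2(mb+1)\Lambda\eta+2m\Lambda\zeta$.
This is at most $L+\eps$ for suitable $b$ and $\log(1/\eta)$ of polynomial size.
\end{proof}

\section{Summary \& Conclusion}\label{sec:concl}

Shortest paths in CAT(0) simplicial complexes of dimension at most three can be computed in polynomial time, whatever the shapes of the cells.
The linear rate comes from restricting each backward step to a geodesic segment, and the polynomial cost per phase comes from the polygon bound of Theorem~\ref{thm:sandwich}.
In all dimensions, quasi-polynomial time suffices.

We do not know whether an analogue of Theorem~\ref{thm:sandwich} holds in dimension four or higher, nor whether the problem is polynomial there.
Our exponents are large, and we have not tried to optimize them.
An exact combinatorial algorithm in dimension two would also be of interest.

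\appendix
\section{Proof of Theorem~\ref{thm:sandwich}}\label{app}

Let $\Sigma$ be the $1$-skeleton of $\X$, and identify $T$ isometrically with a triangle in $\R^2$.
The idea is that a point of $K_T(r)$ can be moved at little cost until one of its geodesics to $s$ or $t$ meets an edge.
The positions in which a given edge obstructs at a given distance are close to a single line.

\subsection{Geodesics that avoid the edges}

\begin{lemma}\label{lem:flat}
Let $p\in\X$ and $z\in T$, and suppose that $[p,z]$ does not meet $\Sigma$.
Then $z'\mapsto d^2(p,z')-|z'|^2$ is affine on a neighborhood of $z$ in $T$.
\end{lemma}
\begin{proof}
The point $z$ lies in the interior of $T$.
If $p\in T$, the claim follows from Lemma~\ref{lem:basic}(i), so let $p\notin T$.

Near an inner point of a triangle, $\X$ is a union of half-spaces, called pages, glued along a plane.
Any two directions at such a point lie in a flat union of at most two pages, where a corner can be shortened.
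So a geodesic through the point either runs in the plane on both sides, or passes straight from one page into another.
Conversely, a straight passage is a local geodesic.
Indeed, folding one page onto a half-space of $\R^3$ and all other pages onto the opposite half-space does not lengthen strings.

If $[p,z]$ ran inside a triangle for some time, it would do so all the time, since it avoids $\Sigma$.
This would force $p\in T$.
Hence $[p,z]$ passes through a sequence of tetrahedra and crosses their common triangles transversally at inner points.
The last tetrahedron has $T$ as a face.
Develop the sequence into $\R^3$, placing consecutive tetrahedra on opposite sides of their common triangle.
The geodesic becomes a straight segment from $\bar p$ to $\bar z$.
For $z'\in T$ near $z$, the segment from $\bar p$ to $\bar z'$ crosses the same open triangles in the same order.
It therefore defines a local geodesic, and hence a geodesic, in $\X$.
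So $d^2(p,z')=|\bar p-\bar z'|^2$, which proves the claim.
\end{proof}

\subsection{A small family of lines}

\begin{lemma}\label{lem:lines}
There is a family of $O(m\log(2+m\Lambda/r))$ lines, each meeting $T$, with the following property.
For every $x\in K_T(r)$, one of the lines contains a point $z$ such that
\[
  |z-x|\le5r\qquad\text{or}\qquad x\pm\tfrac1{61}(z-x)\in K_T(6r).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the lines.}
For each edge $e$ of $\X$ and each scale $\bar\ell=2^ir$ with $0\le i\le\lceil\log_2(2+m\Lambda/r)\rceil$, consider
\[
  \mathcal R(e,\bar\ell)=\bigl\{(y,z)\in e\times T:\ u(y)+d(y,z)+w(z)\le L+6r,\ \ d(y,z)\le2\bar\ell\bigr\}.
\]
This set is compact, and it is convex by Lemma~\ref{lem:basic}(ii).
If it is nonempty, choose pairs $(y_1,z_1)$ and $(y_2,z_2)$ in it such that $y_1,y_2$ are the endpoints of its projection to $e$.
Add a line through $z_1$ and $z_2$ to the family.
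By convexity, whenever $(y,x')\in\mathcal R(e,\bar\ell)$, this line contains a point $z$ with $(y,z)\in\mathcal R(e,\bar\ell)$.
Add the analogous lines with $s$ and $t$ exchanged, and the three lines containing the sides of $T$.
There are at most $6m$ edges, so the family has the stated size.
The sides take care of boundary points, so let $x\in K_T(r)$ be an inner point of $T$.

\emph{Step 2: the first obstruction.}
For $0<\ell\le\min\{u(x),w(x)\}$, let $p_s(\ell)\in[x,s]$ and $p_t(\ell)\in[x,t]$ be the points at distance $\ell$ from $x$.
For small $\ell$, Lemma~\ref{lem:flat} shows that $u(p_s(\ell))+d(p_s(\ell),\cdot)$ is smooth near $x$ in $T$.
This function bounds the convex function $u$ from above, with equality at $x$.
So $u|_T$ is differentiable at $x$, and so is $w|_T$.
Their gradients $\nabla u,\nabla w$ at $x$ have norm at most one.
Define the positive semidefinite forms
\[
  q_u(v)=|v|^2-\ip{\nabla u}{v}^2,\qquad q_w(v)=|v|^2-\ip{\nabla w}{v}^2,
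\]
and the symmetric convex bodies
\[
  \Omega(\ell)=\bigl\{v\in\R^2:\ |v|\le\ell/2,\ \ q_u(v)\le r\ell,\ \ q_w(v)\le r\ell\bigr\}.
\]
Call $\ell$ \emph{obstructed} if there is $v\in\Omega(\ell)$ with $x+v\in T$ such that $[p_s(\ell),x+v]$ or $[p_t(\ell),x+v]$ meets $\Sigma$.
The largest admissible value of $\ell$ is obstructed, because $s,t\in\Sigma$.
Small values are not, because $x\notin\Sigma$.
Geodesics depend continuously on their endpoints, so there is a smallest obstructed value.
From now on $\ell$ denotes this value, and we abbreviate $\Omega=\Omega(\ell)$, $p_s=p_s(\ell)$, and $p_t=p_t(\ell)$.

Let $\ell'<\ell$.
The set $x+\Omega(\ell')$ avoids $\partial T\subset\Sigma$, so it lies in the interior of $T$.
By Lemma~\ref{lem:flat}, the function $v\mapsto d^2(p_s(\ell'),x+v)-|v|^2$ is affine on $\Omega(\ell')$.
The touching argument above identifies it as $\ell'^2+2\ell'\ip{\nabla u}{v}$.
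Since $(\ell'/\ell)\Omega\subset\Omega(\ell')$, we may let $\ell'$ tend to $\ell$.
We obtain $x+\Omega\subset T$ and, for $v\in\Omega$,
\[
  d(p_s,x+v)=\sqrt{(\ell+\ip{\nabla u}{v})^2+q_u(v)}\le\ell+\ip{\nabla u}{v}+r .
\]
The inequality uses $\ell+\ip{\nabla u}{v}\ge\ell/2$.
The same holds for $p_t$, so for all $v\in\Omega$
\begin{equation}\label{eq:upper}
\begin{aligned}
  u(x+v)&\le u(p_s)+d(p_s,x+v)\le u(x)+\ip{\nabla u}{v}+r,\\
  w(x+v)&\le w(p_t)+d(p_t,x+v)\le w(x)+\ip{\nabla w}{v}+r .
\end{aligned}
\end{equation}
Adding these gives $0\le E(x+v)\le3r+\ip{\nabla u+\nabla w}{v}$.
Since $\Omega$ is symmetric,
\begin{equation}\label{eq:kink}
  |\ip{\nabla u+\nabla w}{v}|\le3r\quad\text{and}\quad x+v\in K_T(6r)\qquad\text{for all }v\in\Omega .
\end{equation}

\emph{Step 3: the point $z$.}
As $\ell$ is obstructed, we may assume by symmetry that $[p_s,x']$ contains a point $y$ of an edge $e$, where $x'=x+v_0$ and $v_0\in\Omega$.
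Then $u(y)+d(y,x')\le u(p_s)+d(p_s,x')$.
By~\eqref{eq:upper} and~\eqref{eq:kink},
\[
  u(y)+d(y,x')+w(x')\le L+6r .
\]
Also $d(y,x')\le3\ell/2$.
Let $\bar\ell$ be the smallest scale from Step~1 with $\bar\ell\ge\ell$; it exists because $\ell\le m\Lambda$.
Then $(y,x')\in\mathcal R(e,\bar\ell)$, so the corresponding line contains a point $z$ with $(y,z)\in\mathcal R(e,\bar\ell)$.
Put $\xi=z-x'$.
The triangle inequality gives $|\xi|\le4\bar\ell$.

If $\ell\le r$, then $\bar\ell=r$ and $|z-x|\le5r$, as required.
Otherwise $\bar\ell\le2\ell$ and $|\xi|\le8\ell$.
In this case we show that $\xi\in60\,\Omega$.
Then $z-x=v_0+\xi\in61\,\Omega$, and~\eqref{eq:kink} proves the lemma.

\emph{Step 4: the vector $\xi$ is almost radial.}
Let $\phi=d(y,\cdot)$, let $\bar\phi=\frac12(\phi(x')+\phi(z))$, and let $\delta=\phi(z)-\phi(x')$.
Both $\bar\phi$ and $|\delta|$ are at most $4\ell$.
We have $\phi+w\ge w(y)$ everywhere.
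Since $L\le u(y)+w(y)$, we also have $\phi+w\le w(y)+6r$ at $x'$ and at $z$.
At the midpoint $\mu$ of $x'$ and $z$, the convexity of $w$ and of $\phi$ therefore gives $\bar\phi-6r\le\phi(\mu)\le\bar\phi$.
By~\eqref{eq:cat0}, $\phi(\mu)^2\le\bar\phi^2+\frac14\delta^2-\frac14|\xi|^2$.
Hence
\begin{equation}\label{eq:radial}
  |\xi|^2-\delta^2\le4\bigl(\bar\phi^2-\phi(\mu)^2\bigr)\le48\,r\bar\phi\le192\,r\ell .
\end{equation}

The bounds on $\phi+w$ also give $|w(z)-w(x')+\delta|\le6r$.
Both $E(x')$ and $E(z)$ lie in $[0,6r]$, so $|u(z)-u(x')-\delta|\le12r$.
Thus one function $f\in\{u,w\}$ satisfies $f(z)-f(x')\le-|\delta|+12r$.
Convexity gives $f(z)\ge f(x)+\ip{\nabla f}{z-x}$, and~\eqref{eq:upper} gives $f(x')\le f(x)+\ip{\nabla f}{v_0}+r$.
It follows that $\ip{\nabla f}{\xi}\le-|\delta|+13r$, and so $\ip{\nabla f}{\xi}^2\ge\delta^2-26r|\delta|$.
Together with~\eqref{eq:radial}, this yields
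\[
  q_f(\xi)\le192\,r\ell+104\,r\ell\le300\,r\ell .
\]

Let $f'$ be the other one of $u,w$.
Assume $\xi\ne0$, let $\lambda>0$ be maximal with $\lambda\xi\in\Omega$, and suppose that $\lambda<1/60$.
Then $|\lambda\xi|<8\ell/60<\ell/2$ and $q_f(\lambda\xi)\le r\ell/12$.
By~\eqref{eq:kink},
\begin{align*}
  q_{f'}(\lambda\xi)&=q_f(\lambda\xi)+\ip{\nabla f+\nabla f'}{\lambda\xi}\,\ip{\nabla f-\nabla f'}{\lambda\xi}\\
  &\le\frac{r\ell}{12}+3r\cdot\frac{16\ell}{60}<r\ell .
\end{align*}
All three constraints defining $\Omega$ are strict at $\lambda\xi$, which contradicts the maximality of $\lambda$.
Hence $\xi\in60\,\Omega$.
\end{proof}

\subsection{From lines to a polygon}

\begin{proof}[Proof of Theorem~\ref{thm:sandwich}]
Fix one of the lines from Lemma~\ref{lem:lines}, and let $\psi$ be the signed distance to it.
The line meets $T$, so $|\psi|\le\Lambda$ on $T$.
It suffices to cover the points $x\in K_T(r)$ served by this line with the convex hull of $O(\log(2+\Lambda/r))$ points of $K_T(21r)$.

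First consider the convex set $C=K_T(r)\cap\{|\psi|\le5r\}$.
Take the rectangle in the strip $\{|\psi|\le5r\}$ that has the full width of the strip and the same orthogonal projection onto the line as $C$.
Every point of this rectangle is within $10r$ of $C$, and $E$ is $2$-Lipschitz.
The intersection of the rectangle with $T$ is therefore a polygon in $K_T(21r)$.
It contains $C$ and has at most seven vertices.

Now let $x$ be served by the line, with $|\psi(x)|>5r$, and say $\psi(x)>0$.
Then the second alternative of Lemma~\ref{lem:lines} holds.
So $x$ is the midpoint of a segment in $K_T(6r)$ on which $\psi$ runs from $\frac{60}{61}\psi(x)$ to $\frac{62}{61}\psi(x)$.
Put $\tau_j=5r(62/61)^j$, and choose $j\ge0$ with $\tau_j\le\psi(x)\le\tau_{j+1}$.
The segment meets both lines $\{\psi=\tau_j\}$ and $\{\psi=\tau_{j+1}\}$.
Each of these lines intersects $K_T(6r)$ in a closed segment, and $x$ lies in the convex hull of the endpoints of these two segments.
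Only $O(\log(2+\Lambda/r))$ of the levels $\pm\tau_j$ meet $T$, which completes the proof.
\end{proof}

\end{document}
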